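\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Greg}{G_{\mathrm{reg}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Exact regularity of radial and $K$-finite Schur multipliers}
\author{Claude}
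\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schur multipliers of the Schatten class $S_p$ whose symbol is a function of the distance, supported within the injectivity radius, on a compact Riemannian manifold of dimension $n\geq 4$. For $|\frac1p-\frac12|>\frac1{n-1}$, we find a necessary and sufficient condition for their boundedness. For a symmetric pair $(G,K)$ of rank one and $p>2$ in this range, it describes the $K$-finite multipliers on the regular set and shows that their optimal H\"older exponent is $\frac{n-1}{2}-\frac np$. The case $p=\infty$ is that of matrix coefficients. In Euclidean space, it shows that every bounded radial Fourier multiplier is completely bounded in the same range. The proof rests on a noncommutative form of the density decomposition of Heo, Nazarov and Seeger.
\end{abstract}
\maketitle

\section{Introduction}
The purpose of this article is to identify, as a function space, the regularity of radial Schur multipliers. Let $G$ be a semisimple Lie group with finite center and $K$ a maximal compact subgroup. Dumas (\cite{Dum24b}) found the best exponent $\kappa(G)$ for which all $K$-finite coefficients of unitary representations are H\"older continuous on the regular set. When $G/K$ has rank one and dimension $n$, this exponent is $\frac{n-1}2$, and the same holds for the compact dual (\cite{Dum24a}).

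Such results are of interest because of their role in rigidity theory, which began with Lafforgue's estimate for the pair $(SO(3),SO(2))$ (\cite{Laf08}). In the applications to operator algebras, one has to control a wider class of functions, the \emph{$S_p$-multipliers}. These are the functions $\varphi$ such that multiplying integral kernels by $\varphi(g^{-1}h)$ is bounded on the Schatten class $S_p(L^2(G))$. For $p=\infty$ and compact support, they are exactly the matrix coefficients (\cite{BF84}), and the class grows as $p$ decreases to $2$. Their continuity on spheres is the key to the failure of approximation properties for the noncommutative $L_p$ spaces of higher rank lattices (\cite{LdlS11,dLdlS18}).

The regularity statements in these papers, in \cite{PRdlS22} and in \cite{Dum24a} all amount to testing the multiplier on an operator of rank one. The basic question is whether this test loses anything. For $p$ close to $2$ it does, since de la Salle showed that Besicovitch sets impose further constraints (\cite{dlS26}); the case of the $2$-sphere is studied by Lai and Liu (\cite{LL26}). For $p$ far from $2$, the corresponding question on scalar Fourier multipliers was settled in dimension $n\geq4$ by Heo, Nazarov and Seeger (\cite{HNS11}, see \cite{LS13} for variable coefficients). On the noncommutative side, one has the H\"ormander--Mikhlin condition of \cite{CGPT23}, which is only sufficient, the sharp Bochner--Riesz estimates in dimension two (\cite{Lai22}), and recent work on trees (\cite{GPPW26}). We are not aware of an earlier necessary and sufficient condition for radial symbols on a manifold when $p\neq1,2,\infty$.\medskip

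Given the dimension $n$, put $\kappa=\frac{n-1}2$ and $\jb t=1+|t|$. For a function $f$ on $\R$ and $1\leq q\leq2$, set
\[\|f\|_{\cF_q}=\Big(\int_\R|\hat f(t)|^q\jb t^{\kappa(2-q)}\,dt\Big)^{1/q}.\]
Fix $\eta\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}\eta(2^jr)=1$ for $r>0$. For a function $m$ on $(0,\infty)$, define
\[m_j(r)=\eta(r)m(2^{-j}r),\qquad [m]_q=\sup_{j\in\Z}\|m_j\|_{\cF_q}.\]
We write $p'$ for the exponent conjugate to $p$. Our main result is the following.

\begin{mainthm}\label{thmA}
Let $M$ be a compact connected Riemannian manifold of dimension $n\geq4$, with distance $d$, and let $R$ be smaller than its injectivity radius. Let $1<p<\infty$ satisfy $|\frac1p-\frac12|>\frac1{n-1}$ and put $q=\min(p,p')$. Let $m$ be a bounded measurable function on $(0,\infty)$ which vanishes on $(R,\infty)$. Then $m\circ d$ is a Schur multiplier of $S_p(L^2(M))$ if and only if $[m]_q<\infty$. Its norm and its completely bounded norm are both comparable to $[m]_q$.

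If $m$ also vanishes near $0$, the equivalence remains true for $p=1,\infty$.
\end{mainthm}

The necessity of the condition comes from the rank one test, so the content of the theorem is that this test is sharp, without even a logarithmic loss. The overall strategy for the converse is that of \cite{HNS11}. We expand the symbol into waves $e^{itd}$ and split the input according to its density. The dense part has an image with small support, and the sparse part has an image which is small in $L^2$.

For matrices there is no set of points to sort by density. We replace the measure of the support by the rank, and the density by the norm of a block-diagonal truncation. The truncations at different scales do not commute, and the usual construction of Cuculescu (\cite{Cuc71}) does not control the density of the part which remains. We therefore run the stopping time in the opposite direction, recompute the density after each step, and work with a product of projections which are not nested (Proposition \ref{prop:dec}). The geometry enters through spectral windows of the Laplacian, so no translation invariance is needed. A last step adds up the dyadic pieces of $m$ without loss (Proposition \ref{prop:glue}).

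We now come back to groups. By a \emph{pair of rank one} we mean a connected semisimple Lie group $G$ with finite center and a compact subgroup $K$ such that $G/K$ is a Riemannian symmetric space of rank one, compact or not. On the regular set $\Greg$, a $K$-finite function is determined by finitely many functions of one variable, its radial components (see Section \ref{sec:kfinite}).

\begin{mainthm}\label{thmB}
Let $(G,K)$ be a pair of rank one with $n=\dim G/K\geq4$, and let $\frac{2(n-1)}{n-3}<p\leq\infty$. A bounded $K$-finite function with compact support in $\Greg$ is an $S_p$-multiplier if and only if its radial components belong to $\cF_{p'}$.

In particular, put $s=\frac{n-1}2-\frac np$. Every $K$-finite $S_p$-multiplier is locally in the H\"older--Zygmund class $\mathcal C^s$ on $\Greg$. For any $s'>s$, there is a $K$-bi-invariant $S_p$-multiplier which is not locally in $\mathcal C^{s'}$.
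\end{mainthm}

For $p=\infty$ this gives back the exponent of Dumas in these cases. For finite $p$, it shows that the exponent produced by the rank one test cannot be improved. For spheres, we also treat the two singular points and obtain a description of all bi-invariant multipliers (Corollary \ref{coro:sphere}).

For $1<p<\infty$, $p\neq2$, there are bounded Fourier multipliers of $L^p(\R^n)$ which are not completely bounded (\cite{Pis98,Arh12}). Our last result excludes radial examples in the range of Theorem \ref{thmA}. It is the operator-valued form of the theorem of Heo, Nazarov and Seeger, in the same range of exponents.

\begin{mainthm}\label{thmC}
Let $n\geq4$ and let $1<p<\infty$ satisfy $|\frac1p-\frac12|>\frac1{n-1}$. Every radial Fourier multiplier which is bounded on $L^p(\R^n)$ is bounded on $L^p(\R^n;S_p)$, with a comparable norm.
\end{mainthm}

Some restriction on $p$ is needed in Theorem \ref{thmA}. When $0<|\frac1p-\frac12|<\frac1{2n}$, the indicator function of a ball satisfies $[m]_q<\infty$ and is not a multiplier (\cite{Fef71,PdlST25}). We prove no sufficient condition for the intermediate values of $p$ or for $n\leq3$, and we do not treat symmetric spaces of higher rank.

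\subsection*{Organisation of the paper}
Section \ref{sec:preli} gathers the tools on Schur multipliers and on the Laplacian. In Section \ref{sec:kfinite}, we reduce questions on $K$-finite functions to radial symbols on a compact manifold. Section \ref{sec:single} contains the main estimate, for symbols living at one scale. In Section \ref{sec:sum}, we add up the scales and prove the three theorems.

\section{Preliminaries}\label{sec:preli}
\subsection{Schur multipliers}
We write $\|\cdot\|_p$ for the Schatten norms. Let $\Omega$ be a $\sigma$-finite measure space and $\varphi\in L^\infty(\Omega\times\Omega)$. Multiplication of kernels by $\varphi$ is a bounded map on $S_2(L^2(\Omega))$, and $\varphi$ is a \emph{Schur multiplier of $S_p$} if this map is bounded for $\|\cdot\|_p$ on $S_2\cap S_p$. The completely bounded norm is the norm of the same map over $L^2(\Omega;\ell^2)$. Neither norm changes if we replace $p$ by $p'$ or rescale the measure.

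Most of the work will be done with finite matrices. A \emph{matrix over $\Omega$} is a square matrix indexed by a finite family of points of $\Omega$, repetitions being allowed. Functions on $\Omega$ act as diagonal matrices, and $\varphi\odot X$ is the matrix with entries $\varphi(x,y)X_{xy}$. Put
\[\nm\varphi_p=\sup\{\|\varphi\odot X\|_p : X\text{ a matrix over }\Omega,\ \|X\|_p\leq1\}.\]
For $Q\subset\Omega$, let $\nm\varphi_{p,Q}$ be the same supremum over the $X$ with $X=X1_Q$.

\begin{lem}[{\cite[Thm. 1.19]{LdlS11}}]\label{lem:finite}
If $\Omega$ is a Riemannian manifold and $\varphi$ is bounded and continuous, the completely bounded norm of $\varphi$ on $S_p(L^2(\Omega))$ is $\nm\varphi_p$.
\end{lem}

If $\varphi(x,y)=\langle g_y,f_x\rangle$ with $f_x,g_y$ in a Hilbert space, then
\begin{equation}\label{eq:factor}
\nm\varphi_1\leq\sup_x\|f_x\|\,\sup_y\|g_y\|.
\end{equation}
To a partition $\cQ$ of $\Omega$ we attach the trace preserving conditional expectation $\cE(X)=\sum_{Q\in\cQ}1_QX1_Q$ onto the algebra $\cM$ of block-diagonal matrices. If $E$ is a union of $l$ cells and $Z\geq0$, then
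\begin{equation}\label{eq:pinch}
1_EZ1_E\leq l\,1_E\,\cE(Z)\,1_E.
\end{equation}
Since $Z\mapsto\Tr Z^{q/2}$ is subadditive on positive matrices for $1\leq q\leq2$, we also have
\begin{equation}\label{eq:columns}
\|X\|_q^q\leq\sum_{Q\in\cQ}\|X1_Q\|_q^q.
\end{equation}

Let now $\cQ^0,\cQ^1,\dots$ be partitions, each refining the previous one, with expectations $\cE^i$ and algebras $\cM^i$. Put $D_i=\cE^i-\cE^{i+1}$. This map keeps the entries $(x,y)$ which lie in the same cell of $\cQ^i$ and in different cells of $\cQ^{i+1}$. By interpolation between $q=1$ and $q=2$, matrices $Z_i$ in the range of $D_i$ satisfy
\begin{equation}\label{eq:type}
\Big\|\sum_iZ_i\Big\|_q\leq2\Big(\sum_i\|Z_i\|_q^q\Big)^{1/q}\qquad(1\leq q\leq2).
\end{equation}
We will use the noncommutative Burkholder inequality of Junge and Xu.

\begin{theorem}[{\cite[Thm. 6.1]{JX03}}]\label{thm:JX}
Let $1<q<2$. For every $X$ one can write $D_iX=U_i+V_i+W_i$, with $U_i,V_i,W_i$ in the range of $D_i$, in such a way that
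\[\Big(\sum_i\|U_i\|_q^q\Big)^{\frac1q}+\Big\|\Big(\sum_i\cE^{i+1}(V_i^*V_i)\Big)^{\frac12}\Big\|_q+\Big\|\Big(\sum_i\cE^{i+1}(W_iW_i^*)\Big)^{\frac12}\Big\|_q\leq C_q\|X\|_q.\]
\end{theorem}

\subsection{The spaces $\cF_q$}
Dilations and multiplication by a function of $C_c^\infty(\R)$ are bounded on $\cF_q$. If $f$ is supported in $[\frac12,2]$, the Plancherel--P\'olya inequalities give
\begin{equation}\label{eq:PP}
\|f\|_{\cF_q}^q\asymp\sum_{t\in\Z}|\hat f(t)|^q\jb t^{\kappa(2-q)}.
\end{equation}
By H\"older's inequality, for $T\geq1$,
\begin{equation}\label{eq:holder}
\int_{T\leq|t|\leq2T}|\hat f(t)|\,dt\leq CT^{-s}\|f\|_{\cF_q},\qquad s=\kappa-\frac n{q'}.
\end{equation}
Thus $\cF_q\subset\mathcal C^s$ when $s>0$. This is the case if $n\geq4$ and $q<q_0$, where
\[q_0=\frac{2\kappa}{\kappa+1}=\frac{2(n-1)}{n+1}.\]
The hypothesis on $p$ in Theorem \ref{thmA} is exactly $q<q_0$.

\subsection{Spectral windows and partitions}\label{sec:windows}
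Let $M$ and $R$ be as in Theorem \ref{thmA}. After scaling the metric by a power of $2$, the diameter is at most $\frac12$, so that $m_j=0$ for $j<0$. Fix $R'$ strictly between $R$ and the injectivity radius. For $j\geq0$, let $M_j$ be $M$ with all distances multiplied by $2^j$. In this subsection and in Section \ref{sec:single}, the distance $d$, the volume and the operator $P=\sqrt{-\Delta}$ are those of $M_j$, and \emph{no constant depends on $j$}. In normal coordinates on small balls, these metrics form a relatively compact family in $C^\infty$.

The local Weyl bound on $M$ (\cite[Section 4.2]{Sog17}), summed over unit intervals and rescaled, reads
\begin{equation}\label{eq:weyl}
\|1_{[T,T+\rho]}(P)\delta_x\|^2\leq C\rho(T+\rho)^{2\kappa}\qquad(T\geq0,\ \rho\geq1),
\end{equation}
the norm being that of $L^2(M_j)$. Fix an integer $N>n$, on which the constants may depend, and set
\[w_{T,\rho}(\lambda)=(1+|\lambda-T|/\rho)^{-N}.\]
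Let $L\geq1$ and $\Pi=1_{[T-L\rho,T+L\rho]}(P)$. Summing \eqref{eq:weyl} over intervals of length $\rho$, we get
\begin{equation}\label{eq:weyl2}
\begin{aligned}
\|w_{T,\rho}(P)\delta_x\|^2&\leq C\rho(T+\rho)^{2\kappa},\\
\|(1-\Pi)w_{T,\rho}(P)\delta_x\|^2&\leq CL^{n-2N}\rho(T+\rho)^{2\kappa}.
\end{aligned}
\end{equation}
We will also use finite propagation speed: if $\chi$ is even and $\hat\chi$ is supported in $[-r,r]$, then $\chi(P)\delta_x$ is supported in the closed ball $B(x,r)$.

Fix a smooth embedding $\iota:M\to\R^\nu$ which is $2^{-5}$-Lipschitz, and a vector $\theta\in\{0,\frac13\}^\nu$. The letter $\rho$ will always be one of $1,2,4,\dots$ Let $\cQ_\rho$ be the partition of $M_j$ obtained by pulling back the cubes of the grid $\theta+2^{-j}\rho^{-1}\Z^\nu$, and let $\cE_\rho$ and $\cM_\rho$ be the associated expectation and algebra. The cells have diameter at most $C/\rho$, a ball of radius $1/\rho$ meets at most $2^\nu$ of them, and $\cM_{2\rho}\subset\cM_\rho$.

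\section{$K$-finite multipliers}\label{sec:kfinite}
Let $(G,K)$ be a pair of rank one. Denote by $o$ the base point of $G/K$ and by $D\in(0,\infty]$ the diameter of $G/K$, which is also its injectivity radius. Put $r(g)=d(o,go)$ and $\Greg=\{0<r<D\}$. Let $r\mapsto\exp(rH)o$ be a unit speed geodesic, $K_H$ the stabiliser of $H$ in $K$, and $Z$ the quotient of $K\times K$ by the diagonal copy of $K_H$. Polar coordinates show that $(k_1,k_2,r)\mapsto k_1\exp(rH)k_2^{-1}$ is a diffeomorphism from $Z\times(0,D)$ onto $\Greg$.

A bounded function $\varphi$ on $G$ is \emph{$K$-finite} if its translates under $K\times K$ span a finite dimensional space. On $\Greg$ we can then write
\[\varphi=\sum_{i=1}^lf_i(r)Y_i(z),\]
where $Y_1,\dots,Y_l$ are smooth and orthonormal in $L^2(Z)$. We call the $f_i$ the \emph{radial components} of $\varphi$. The next reduction follows the pattern of \cite[Section 3]{Dum24b}.

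\begin{lem}\label{lem:kfinite}
Assume that $\varphi$ has compact support in $\Greg$. Then $\varphi$ is an $S_p$-multiplier if and only if each $f_i\circ r$ is one.
\end{lem}
\begin{proof}
The $S_p$-multipliers form an algebra which contains $C_c^\infty(G)$ and is stable under averaging over $K\times K$. Choose $\chi\in C_c^\infty(0,D)$ equal to $1$ on the supports of the $f_i$. Then $f_i\circ r$ is the average of $\varphi\,\chi(r)\overline{Y_i}$, and $\varphi=\sum_i(f_i\circ r)\,\chi(r)Y_i$.
\end{proof}

\begin{lem}\label{lem:compact}
Let $R<D$. There is a compact manifold $M$ of dimension $n$ and injectivity radius larger than $R$ with the following property. Let $m$ vanish on $(R,\infty)$. If $m\circ r$ is an $S_p$-multiplier on $G$, then $m\circ d$ is a Schur multiplier of $S_p(L^2(M))$. If the latter is completely bounded, then $m\circ r$ is an $S_p$-multiplier on $G$.
\end{lem}
\begin{proof}
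Under $L^2(G)\simeq L^2(G/K)\otimes L^2(K)$, the multiplier of $m\circ r$ is the amplification of the multiplier of $m\circ d$ on $G/K$. If $G$ is compact, take $M=G/K$.

Otherwise, by \cite{Bor63} and residual finiteness, $G/K$ has a compact quotient $M$ with injectivity radius larger than $10R$. Partition either space into Borel sets $E_i$ of diameter at most $R$, whose $R$-neighbourhoods $E_i^+$ fall into finitely many families of disjoint sets. The symbol is supported in $\bigcup_iE_i\times E_i^+$, and on each family the multiplier acts block by block. Its norm is therefore comparable to that of its restriction to a ball of radius $2R$, and the same holds for the completely bounded norm. All these balls, in both spaces, are isometric.
\end{proof}

\section{Boundedness at a single scale}\label{sec:single}
\subsection{Oscillatory kernels}
An \emph{amplitude} is a smooth function $a$ on $M_j\times M_j$ supported in the set
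\[\{\tfrac14\leq d\leq\min(4,2^jR')\}.\]
On this set $d$ is smooth, with derivatives bounded uniformly in $j$. From now on, constants may depend on bounds for finitely many derivatives of $a$. For $t\in\Z$, put
\[k_t(x,y)=a(x,y)e^{itd(x,y)},\]
and let $\Op(k_t)$ be the integral operator with this kernel.

Since $|\nabla d|=1$, we have in either variable
\begin{equation}\label{eq:eikonal}
(P^2-t^2)(be^{itd})=-\big(\Delta b+2it\langle\nabla b,\nabla d\rangle+itb\,\Delta d\big)e^{itd}.
\end{equation}
We will combine this identity with the elementary inequality
\begin{equation}\label{eq:Lambda}
w_{|t|,\rho}(P)^{-1}\leq C(1+\Lambda_{t,\rho}^2)^N,\qquad\text{where }\Lambda_{t,\rho}=\frac{P^2-t^2}{\rho(|t|+\rho)}.
\end{equation}

\begin{lem}\label{lem:op}
We have $\Op(k_t)=\jb t^{-\kappa}w_{|t|,1}(P)\,S\,w_{|t|,1}(P)$ for an operator $S$ with $\|S\|\leq C$.
\end{lem}
\begin{proof}
The map $y\mapsto\nabla_xd(x,y)=-\exp_x^{-1}(y)/d(x,y)$ is a submersion into the unit sphere, so the mixed Hessian of $d$ has rank $n-1$. Freezing one coordinate of $x$ and one of $y$, H\"ormander's estimate for nondegenerate phases (\cite[Thm. 2.1.1]{Sog17}) gives $\|\Op(k_t)\|\leq C\jb t^{-\kappa}$. This local bound is enough because $k_t$ vanishes for $d>4$.

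By \eqref{eq:eikonal}, composing $\Op(k_t)$ with $\Lambda_{t,1}$ on either side only replaces $a$ by another amplitude, with bounds uniform in $t$. Hence $(1+\Lambda_{t,1}^2)^N\Op(k_t)(1+\Lambda_{t,1}^2)^N$ has norm at most $C\jb t^{-\kappa}$, and we conclude by \eqref{eq:Lambda}.
\end{proof}

\begin{lem}\label{lem:vectors}
Let $T\geq0$ and $\rho\geq1$. There are real functions $v_x\in L^2(M_j)$, for $x\in M_j$, with the following properties.
\begin{enumerate}
\item The function $v_x$ is supported in $B(x,1/\rho)$.
\item The bounds \eqref{eq:weyl2} hold with $v_x$ in place of $w_{T,\rho}(P)\delta_x$.
\item If $||t|-T|\leq\rho$, then $k_t(x,y)=\jb t^{-\kappa}\langle S_tv_y,v_x\rangle$ with $\|S_t\|\leq C$.
\end{enumerate}
In particular, $\nm{k_t}_1\leq C\jb t^\kappa$.
\end{lem}
\begin{proof}
Let $\chi_0$ be the convolution of $(1+|\cdot|)^{-N}$ with a nonzero, nonnegative, even Schwartz function whose Fourier transform is supported in $[-1,1]$. Then $\chi_0\asymp(1+|\cdot|)^{-N}$. The even function
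\[\chi(\lambda)=\chi_0\big((\lambda-T)/\rho\big)+\chi_0\big((\lambda+T)/\rho\big)\]
is comparable to $w_{T,\rho}$ on $[0,\infty)$, and $\hat\chi$ is supported in $[-1/\rho,1/\rho]$. So $v_x=\chi(P)\delta_x$ satisfies (1) and (2). If $||t|-T|\leq\rho$, then $w_{|t|,1}\leq C\chi$ on $[0,\infty)$, and (3) follows from Lemma \ref{lem:op}. The last assertion is \eqref{eq:factor} with $T=|t|$ and $\rho=1$.
\end{proof}

We can already prove the necessity of our condition.

\begin{prop}\label{prop:nec}
Let $1\leq q\leq2$ and let $m$ vanish on $(R,\infty)$. If $m\circ d$ is a Schur multiplier of $S_q(L^2(M))$ of norm at most $1$, then $[m]_q\leq C$.
\end{prop}
\begin{proof}
We work on $M_j$, where the symbol is $m(2^{-j}d)$. Let $\psi\geq0$ be a bump function of integral $1$ at unit scale, and $B$ a ball of bounded radius containing the $4$-neighbourhood of its support. Apply the multiplier to the rank one operator with kernel $1_B(x)1_B(y)$. We obtain an operator $Y$ with $\|Y\|_q\leq C$.

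Fix a smooth function $\chi_R$ which is $1$ on $[0,R]$ and $0$ on $[R',\infty)$. Consider the amplitude
\[a(x,y)=\psi(x)\,\eta(d)\,\chi_R(2^{-j}d)\,\mathcal J(x,y)^{-1},\]
where $\mathcal J$ is the density of the volume in polar coordinates around $x$, the unit sphere having mass $1$. Then $\langle Y,\Op(k_t)\rangle=\int m_j(r)e^{-itr}dr=\hat m_j(t)$.

We claim that for finitely supported $(c_t)$,
\[\Big\|\sum_t\jb t^\kappa c_t\Op(k_t)\Big\|_p\leq C\Big(\sum_t\jb t^{2\kappa}|c_t|^p\Big)^{1/p}\qquad(2\leq p\leq\infty).\]
For $p=2$ this is Parseval's identity in the variable $r=d(x,y)$. For $p=\infty$ it follows from Lemma \ref{lem:op} and the Cauchy--Schwarz inequality, because $\sum_tw_{|t|,1}^2\leq C$. The other values follow by interpolation. Taking $p=q'$ and pairing with $Y$, we get $\sum_t\jb t^{2\kappa}|\jb t^{-\kappa}\hat m_j(t)|^q\leq C$. We conclude by \eqref{eq:PP}.
\end{proof}

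\subsection{Rank and interaction estimates}
The next two lemmas replace the two geometric facts used in \cite{HNS11}: nearby spheres lie in a thin shell, and distant spherical waves are almost orthogonal.

\begin{lem}\label{lem:rank}
Let $T\geq\rho$ and $L\geq1$. For $T\leq|t|<T+\rho$ we can write $k_t=k_t'+k_t''$, with
\[\nm{k_t''}_1\leq C\rho L^{\frac n2-N}T^\kappa,\]
in such a way that the following holds. For every projection $e\in\cM_\rho$, the ranges of all the matrices $k_t'\odot(eZ)$, as $t$ and $Z$ vary, lie in one subspace of dimension at most $CL^n(T/\rho)^{2\kappa}\Tr e$.
\end{lem}
\begin{proof}
Take $v_x$ and $S_t$ from Lemma \ref{lem:vectors}, and $\Pi$ as in \eqref{eq:weyl2}. For $Q\in\cQ_\rho$, let $Q^+$ be the closed $1/\rho$-neighbourhood of $Q$. The operator $\Theta=1_{Q^+}\Pi1_{Q^+}$ on $L^2(Q^+)$ satisfies $0\leq\Theta\leq1$, and by \eqref{eq:weyl},
\[\Tr\Theta\leq C\rho^{-n}\cdot L\rho\,(LT)^{2\kappa}=CL^n(T/\rho)^{2\kappa}.\]
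The projection $\pi_Q=1_{[1/2,1]}(\Theta)$ has rank at most $2\Tr\Theta$. For $x\in Q$, the function $v_x$ belongs to $L^2(Q^+)$, so
\[\|(1-\pi_Q)v_x\|^2\leq2\langle(1-\Theta)v_x,v_x\rangle=2\|(1-\Pi)v_x\|^2\leq CL^{n-2N}\rho T^{2\kappa}.\]
Define $k'_t(x,y)=\jb t^{-\kappa}\langle S_tv_y,\pi_Qv_x\rangle$ for $x\in Q$. The bound on $k_t''$ follows from \eqref{eq:factor}.

Let $(f_{Q,l})_l$ be an orthonormal basis of the range of $\pi_Q$, and put $h_{Q,l}(x)=1_Q(x)\langle f_{Q,l},v_x\rangle$. Then $k_t'(x,y)=\sum_{Q,l}h_{Q,l}(x)g_{t,Q,l}(y)$ for some functions $g_{t,Q,l}$, and the $h_{Q,l}$ do not depend on $t$. Hence the range of $k_t'\odot(eZ)$ lies in the sum of the ranges of the matrices $h_{Q,l}\,1_Qe$. Since $e$ is block-diagonal, $\sum_Q\rank(1_Qe)=\Tr e$.
\end{proof}

\begin{lem}\label{lem:inter}
Let $T\geq\rho$. There is a positive linear map $\Psi$ on matrices over $M_j$ such that
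\[\|\Psi(Z)\|_\infty\leq C\rho T^{2\kappa}\|\cE_\rho Z\|_\infty\qquad(Z\geq0),\]
and such that, for $t\geq T/2$ with $|t-T|\leq\rho$ and all matrices $A,B,A',B'$,
\[|\langle k_t\odot(A'B'),AB\rangle|\leq CT^{-\kappa}\Tr\big(A'A'^*\Psi(AA^*)\big)^{\frac12}\Tr\big(B'^*B'\Psi(B^*B)\big)^{\frac12}.\]
\end{lem}
\begin{proof}
With $v_x$ as in Lemma \ref{lem:vectors}, let $\Psi$ be the Schur multiplier with symbol $\langle v_x,v_{x'}\rangle$, which is real and symmetric. Then $\Psi(Z)=\int b_zZb_z\,dz$, where $b_z(x)=v_x(z)$. The function $b_z$ is supported in $B(z,1/\rho)$, so \eqref{eq:pinch} gives $b_zZb_z\leq C\|\cE_\rho Z\|_\infty b_z^2$. Since $\int b_z(x)^2dz=\|v_x\|^2$, the first estimate follows.

For the second one, we expand both matrix products:
\[\langle k_t\odot(A'B'),AB\rangle=\jb t^{-\kappa}\sum_{i,i'}\Big\langle S_t\sum_yB'_{i'y}\overline{B_{iy}}\,v_y,\ \sum_x\overline{A'_{xi'}}A_{xi}\,v_x\Big\rangle.\]
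We have
\[\sum_{i,i'}\Big\|\sum_x\overline{A'_{xi'}}A_{xi}\,v_x\Big\|^2=\Tr\big(A'A'^*\Psi(AA^*)\big),\]
and similarly on the other side. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{The density decomposition}
All sequences $(X_t)$ below are finitely supported and consist of matrices over one family of points. The hypothesis $n\geq4$ is used in the form $\kappa>1$.

\begin{prop}\label{prop:dec}
Let $\gamma>1/\kappa$ and $u\geq1$. Let $(X_t)_{t\geq1}$ satisfy $\|X_t\|_\infty\leq1$, and put $\fm=\sum_tt^{2\kappa}\|X_t\|_1$. Then
\[\sum_{t\geq1}t^\kappa k_t\odot X_t=Y+Y'+Y'',\]
where
\[\|Y\|_2^2\leq Cu^\gamma\fm,\qquad\rank Y'\leq C\fm/u,\qquad\|Y''\|_1\leq C\fm/u.\]
\end{prop}
\begin{proof}
Choose $0<\epsilon<\kappa-1$ with $\frac{1+\epsilon}{\kappa-\epsilon}\leq\gamma$, then $N$ with $\epsilon(N-\frac n2)\geq2n$. Put
\[L_\rho=(u\rho)^{\epsilon/n},\qquad\sigma_\rho=u(u\rho)^\epsilon\rho^{-2\kappa}.\]
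A \emph{block} of length $\rho$ is a set of integers $J=[T,T+\rho)$, where $T$ is a positive multiple of $\rho$. Two blocks are nested or disjoint. By the polar decomposition, $X_t=A_tB_t$ with $A_t,B_t$ contractions and $\|A_t\|_2^2=\|B_t\|_2^2=\|X_t\|_1$.\smallskip

\emph{Step 1: the stopping time.} Put $A_t^{(1)}=A_t$. Suppose that the $A_t^{(\rho)}$ are defined. For each block $J$ of length $\rho$, let
\[Z_J=\cE_\rho\Big(\sum_{t\in J}A_t^{(\rho)}A_t^{(\rho)*}\Big),\qquad e_J=1_{(\sigma_\rho,\infty)}(Z_J)\in\cM_\rho,\]
and set $A_t^{(2\rho)}=(1-e_J)A_t^{(\rho)}$ for $t\in J$. For $t<\rho$, set $A_t^{(2\rho)}=A_t^{(\rho)}$. Let $\tilde A_t$ be the final value, so that
\begin{equation}\label{eq:removed}
A_t-\tilde A_t=\sum_{J\ni t}e_JA_t^{(|J|)}.
\end{equation}

Let $J$ have length $\rho$. For $t\in J$ we have $\tilde A_t=WA_t^{(2\rho)}$, where $W$ is the product of the $1-e_{J'}$ over the blocks $J'\supsetneq J$. The contraction $W$ does not depend on $t\in J$. It also belongs to $\cM_\rho$, because the later steps use finer partitions. Therefore
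\begin{equation}\label{eq:low}
\Big\|\cE_\rho\Big(\sum_{t\in J}\tilde A_t\tilde A_t^*\Big)\Big\|_\infty=\|W(1-e_J)Z_J(1-e_J)W^*\|_\infty\leq\sigma_\rho.
\end{equation}
Moreover,
\[\sigma_\rho\Tr e_J\leq\Tr(e_JZ_J)=\sum_{t\in J}\big(\|A_t^{(\rho)}\|_2^2-\|A_t^{(2\rho)}\|_2^2\big).\]
For each $t$ these differences telescope in $\rho$, whence
\begin{equation}\label{eq:mass}
\sum_{J=[T,T+\rho)}T^{2\kappa}\sigma_\rho\Tr e_J\leq\fm.
\end{equation}
The same construction applied to $(B_t^*)$ gives matrices $\tilde B_t^*$, and \eqref{eq:low} holds for $\tilde B_t^*\tilde B_t$. We write
\[X_t=\tilde X_t+(A_t-\tilde A_t)B_t+\tilde A_t(B_t-\tilde B_t),\qquad\tilde X_t=\tilde A_t\tilde B_t.\]

\emph{Step 2: the dense part.} By \eqref{eq:removed}, the second term contributes
\[\sum_J\sum_{t\in J}t^\kappa k_t\odot\big(e_JA_t^{(|J|)}B_t\big).\]
For each $J=[T,T+\rho)$, split $k_t$ according to Lemma \ref{lem:rank} with $L=L_\rho$. By \eqref{eq:mass}, the terms in $k_t'$ add up to a matrix of rank at most
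\[C\sum_J(u\rho)^\epsilon(T/\rho)^{2\kappa}\Tr e_J=\frac Cu\sum_JT^{2\kappa}\sigma_\rho\Tr e_J\leq\frac{C\fm}u.\]
We have $\|e_JA_t^{(\rho)}B_t\|_1\leq\|X_t\|_1$, and $\rho L_\rho^{n/2-N}\leq(u\rho)^{-1}$ by the choice of $N$. So the terms in $k_t''$ have total $S_1$ norm at most
\[C\sum_t\sum_\rho(u\rho)^{-1}t^{2\kappa}\|X_t\|_1\leq\frac{C\fm}u.\]
The third term is treated in the same way after taking adjoints, which replaces $t$ by $-t$ and changes the amplitude. This defines $Y'$ and $Y''$.\smallskip

\emph{Step 3: the sparse part.} It remains to estimate $Y=\sum_tY_t$, where $Y_t=t^\kappa k_t\odot\tilde X_t$. Since $\|\tilde X_t\|_2^2\leq\|X_t\|_1$, we have $\sum_t\|Y_t\|_2^2\leq C\fm$. Let $\rho_0$ be the smallest power of $2$ with $\rho_0^{\kappa-\epsilon}\geq u^{1+\epsilon}$, so that $\rho_0\leq2u^\gamma$. The Cauchy--Schwarz inequality gives
\[\Big\|\sum_{t<\rho_0}Y_t\Big\|_2^2+\sum_{|t-t'|<2\rho_0}|\langle Y_t,Y_{t'}\rangle|\leq C\rho_0\fm.\]
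It is thus enough to prove that, for each $t'$,
\begin{equation}\label{eq:far}
\sum_{\rho_0\leq t\leq t'-2\rho_0}|\langle Y_{t'},Y_t\rangle|\leq C\rho_0\,t'^{2\kappa}\|X_{t'}\|_1.
\end{equation}

Among the blocks $[T,T+\rho)$ with $\rho\geq\rho_0$ and $T+2\rho\leq t'$, consider the maximal ones. They cover the range of $t$ in \eqref{eq:far}. By maximality, each of them satisfies $T=\rho$ or $t'-T<4\rho$, so there are at most three of each length. Fix such a block $J$ and put $T'=t'-T$. Then $T'\geq2\rho$ and $TT'\leq4\rho t'$. For $t\in J$, we have $t'-t\geq T'/2$ and $|t'-t-T'|\leq\rho$.

Since $k_{t'}\overline{k_t}=|a|^2e^{i(t'-t)d}$, we may apply Lemma \ref{lem:inter} with the amplitude $|a|^2$ and with $T'$ in place of $T$. Using the Cauchy--Schwarz inequality in $t$, we find that $\sum_{t\in J}|\langle Y_{t'},Y_t\rangle|$ is at most
\[C\Big(\frac{Tt'}{T'}\Big)^\kappa\Tr\Big(\tilde A_{t'}\tilde A_{t'}^*\Psi\Big(\sum_{t\in J}\tilde A_t\tilde A_t^*\Big)\Big)^{\frac12}\Tr\Big(\tilde B_{t'}^*\tilde B_{t'}\Psi\Big(\sum_{t\in J}\tilde B_t^*\tilde B_t\Big)\Big)^{\frac12}.\]
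By \eqref{eq:low}, both traces are at most $C\rho T'^{2\kappa}\sigma_\rho\|X_{t'}\|_1$. Hence
\[\sum_{t\in J}|\langle Y_{t'},Y_t\rangle|\leq C(TT't')^\kappa\rho\,\sigma_\rho\|X_{t'}\|_1\leq Cu^{1+\epsilon}\rho^{1+\epsilon-\kappa}\,t'^{2\kappa}\|X_{t'}\|_1.\]
As $1+\epsilon<\kappa$, the sum over $\rho\geq\rho_0$ is dominated by its first term. Finally $u^{1+\epsilon}\rho_0^{1+\epsilon-\kappa}\leq\rho_0$, which proves \eqref{eq:far}.
\end{proof}

\begin{theorem}\label{thm:single}
For $1\leq q<q_0$ and any sequence $(X_t)_{t\in\Z}$,
\[\Big\|\sum_t\jb t^\kappa k_t\odot X_t\Big\|_q\leq C\Big(\sum_t\jb t^{2\kappa}\|X_t\|_q^q\Big)^{1/q}.\]
\end{theorem}
\begin{proof}
The case $q=1$ and the term $t=0$ are covered by Lemma \ref{lem:vectors}. By complex conjugation of the entries, we may restrict to $t\geq1$, and we may replace $\jb t$ by $t$. Let $\mathcal T(X)=\sum_{t\geq1}t^\kappa k_t\odot X_t$. We view $X=(X_t)$ as an element of a direct sum of matrix algebras with the trace $\sum_tt^{2\kappa}\Tr X_t$, and write $L_q$ for the associated spaces.

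Fix $q_1\in(q,q_0)$ and put $\gamma=2/q_1-1$, so that $\gamma>1/\kappa$. Let $\|X\|_{L_\infty}\leq1$ and $\fm=\|X\|_{L_1}$, and let $\mathcal N(\lambda)$ be the number of singular values of $\mathcal T(X)$ larger than $\lambda$. For $\lambda\leq1$, the case $q=1$ gives $\mathcal N(\lambda)\leq C\fm/\lambda\leq C\fm\lambda^{-q_1}$. For $\lambda>1$, Proposition \ref{prop:dec} with $u=\lambda^{q_1}$ gives
\[\mathcal N(\lambda)\leq4\lambda^{-2}\|Y\|_2^2+\rank Y'+2\lambda^{-1}\|Y''\|_1\leq C\fm\lambda^{-q_1}.\]
By homogeneity,
\[\|\mathcal T(X)\|_{q_1,\infty}\leq C\|X\|_{L_1}^{1/q_1}\|X\|_{L_\infty}^{1-1/q_1}\]
for all $X$. This means that $\mathcal T$ maps the Lorentz space $L_{q_1,1}=(L_1,L_\infty)_{1-1/q_1,1}$ into $S_{q_1,\infty}$ (\cite[Section 3.5]{BL76}). Real interpolation with the case $q=1$ (\cite[Section 2]{PX03}) gives the result, with a constant independent of the size of the matrices.
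\end{proof}

\section{Summing the scales}\label{sec:sum}
\subsection{A H\"ormander condition}
We first show that the multipliers of the previous section are nearly constant, in multiplier norm, on small cells. We still work on $M_j$.

\begin{lem}\label{lem:gain}
Let $1\leq q<q_0$ and let $\varphi=\sum_tc_tk_t$ with $\sum_t|c_t|^q\jb t^{\kappa(2-q)}\leq1$. Then $\nm\varphi_q\leq C$. Moreover, there is $\delta=\delta(q)>0$ such that for $Q\in\cQ_\rho$ and $y_Q\in Q$,
\[\nm{\varphi(x,y)-\varphi(x,y_Q)}_{q,Q}\leq C\rho^{-\delta}.\]
\end{lem}
\begin{proof}
We have $\sum|c_t|\leq C$ by H\"older's inequality, so we may assume that the sum is finite. The first assertion is Theorem \ref{thm:single} with $X_t=\jb t^{-\kappa}c_tX$.

Put $h_t(x,y)=k_t(x,y)-k_t(x,y_Q)$. We claim that
\begin{equation}\label{eq:gain1}
\nm{h_t}_{1,Q}\leq C\rho^{-1/2}\jb t^\kappa.
\end{equation}
Let $\psi$ be equal to $1$ on $Q$ and supported in a ball of radius $C/\rho$, with $|\nabla^l\psi|\leq C_l\rho^l$. Put $F_x=\psi\,k_t(x,\cdot)$. By \eqref{eq:eikonal}, $\|\Lambda_{t,\rho}^lF_x\|\leq C_l\rho^{-n/2}$ for all $l$. With $w=w_{|t|,\rho}$, write
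\[F_x(y)=\langle w(P)^{-1}F_x,w(P)\delta_y\rangle.\]
Then \eqref{eq:Lambda}, \eqref{eq:weyl2} and \eqref{eq:factor} give
\[\nm{k_t}_{1,Q}\leq C\rho^{-n/2}\rho^{1/2}(|t|+\rho)^\kappa=C(1+|t|/\rho)^\kappa.\]
The symbol $k_t(x,y_Q)$ is bounded and depends only on $x$. So \eqref{eq:gain1} holds for $|t|\geq\rho^{1/2}$. For $|t|<\rho^{1/2}$, the function $F_x=\psi\,h_t(x,\cdot)$ satisfies $|\nabla^lF_x|\leq C_l\jb t\rho^{l-1}$. The same argument with $w=w_{0,\rho}$ gives $\nm{h_t}_{1,Q}\leq C\jb t/\rho$, and \eqref{eq:gain1} follows.

Now consider the map $(X_t)\mapsto\sum_t\jb t^\kappa h_t\odot(X_t1_Q)$, with the norms of Theorem \ref{thm:single}. By \eqref{eq:gain1}, it has norm at most $C\rho^{-1/2}$ at the exponent $1$. At an exponent $q_1\in(q,q_0)$, it has norm at most $C$. Indeed, Theorem \ref{thm:single} applies to rectangular matrices, seen as corners of square ones, and so also when all column points are replaced by $y_Q$. Complex interpolation concludes the proof.
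\end{proof}

The next proposition plays the role of the atomic argument in \cite{HNS11}, and it is close in spirit to \cite{CGPT23}. The factorisation in its proof is the usual one behind the atomic decomposition of noncommutative Hardy spaces (\cite{BCPY10}).

\begin{prop}\label{prop:glue}
Let $1<q<2$ and $0<\zeta<1$. Let $\cQ^0,\cQ^1,\dots$ be partitions of a set $\Omega$, each refining the previous one, and choose a point $y_Q$ in each cell. Let $\varphi_0,\dots,\varphi_{I-1}$ be functions on $\Omega\times\Omega$ such that:
\begin{enumerate}
\item $\varphi_i(x,y)=0$ unless $x,y$ lie in the same cell of $\cQ^i$ and in different cells of $\cQ^{i+1}$;
\item $\nm{\varphi_i}_q\leq1$;
\item $\nm{\varphi_i(x,y)-\varphi_i(x,y_Q)}_{q,Q}\leq\zeta^l$ for all $l\geq0$ and $Q\in\cQ^{i+1+l}$, and the same holds for the transposed symbols.
\end{enumerate}
Then $\nm{\sum_i\varphi_i}_q\leq C(q,\zeta)$.
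\end{prop}
\begin{proof}
By (1), $(\sum_i\varphi_i)\odot X=\sum_i\varphi_i\odot D_iX$. Decompose $D_iX$ as in Theorem \ref{thm:JX}. The terms $U_i$ are controlled by (2) and \eqref{eq:type}. Transposition exchanges the roles of $V_i$ and $W_i$. So it suffices to bound $\sum_{i<I}\varphi_i\odot V_i$.

Let $\varepsilon>0$. For $0\leq i\leq I$, define the positive invertible matrix $s_i$ by
\[s_i^2=\varepsilon+\sum_{i\leq l<I}\cE^{l+1}(V_l^*V_l)\in\cM^{i+1}.\]
The matrices $s_i^{2-q}$ decrease with $i$, by operator monotonicity. Define $\beta_l\geq0$ by $\beta_l^2=s_l^{2-q}-s_{l+1}^{2-q}$ for $l<I$ and $\beta_I^2=s_I^{2-q}$. Then $\beta_l\in\cM^{l+1}$ and
\[V_i=\sum_{l=i}^IZ_{i,l}\,\beta_l,\qquad\text{where }Z_{i,l}=V_i\,s_i^{q-2}\beta_l.\]
Both $Z_{i,l}$ and $Z_{i,l}\beta_l$ are in the range of $D_i$. The concavity of $Z\mapsto\Tr Z^{q/2}$ gives
\[\sum_{i,l}\|Z_{i,l}\|_2^2=\sum_i\Tr\big((s_i^2-s_{i+1}^2)s_i^{q-2}\big)\leq\frac2q\sum_i\Tr(s_i^q-s_{i+1}^q)\leq\frac2q\|s_0\|_q^q.\]
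Define $r\geq2$ by $\frac1q=\frac12+\frac1r$. Then
\[\Big(\sum_l\|\beta_l\|_r^r\Big)^{1/r}\leq\Big\|\Big(\sum_l\beta_l^2\Big)^{1/2}\Big\|_r=\|s_0\|_q^{1-q/2}.\]

Put $\varphi_{i,l}(x,y)=\varphi_i(x,y_Q)$ for $y\in Q\in\cQ^{l+1}$. This symbol is bounded by $1$. Its Schur multiplier commutes with right multiplication by $\beta_l$. Hence
\[\sum_i\varphi_i\odot V_i=\sum_l\Big(\sum_{i\leq l}\varphi_{i,l}\odot Z_{i,l}\Big)\beta_l+\sum_{i\leq l}E_{i,l},\]
where $E_{i,l}=(\varphi_i-\varphi_{i,l})\odot(Z_{i,l}\beta_l)$. For fixed $l$, the matrices $\varphi_{i,l}\odot Z_{i,l}$ have disjoint supports. By H\"older's inequality for the product of a row and a column, the first sum has $S_q$ norm at most
\[\Big(\sum_{i,l}\|Z_{i,l}\|_2^2\Big)^{1/2}\Big\|\Big(\sum_l\beta_l^2\Big)^{1/2}\Big\|_r\leq C\|s_0\|_q.\]
For the second sum, \eqref{eq:columns}, (3) and H\"older's inequality give
\[\|E_{i,l}\|_q^q\leq\zeta^{q(l-i)}\sum_{Q\in\cQ^{l+1}}\|Z_{i,l}1_Q\|_2^q\,\|\beta_l1_Q\|_r^q\leq\zeta^{q(l-i)}\|Z_{i,l}\|_2^q\,\|\beta_l\|_r^q.\]
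As $E_{i,l}$ is in the range of $D_i$, \eqref{eq:type} and H\"older's inequality yield, for each $h\geq0$,
\[\Big\|\sum_iE_{i,i+h}\Big\|_q\leq2\zeta^h\Big(\sum_i\|Z_{i,i+h}\|_2^2\Big)^{1/2}\Big(\sum_l\|\beta_l\|_r^r\Big)^{1/r}\leq C\zeta^h\|s_0\|_q.\]
We sum over $h$ and let $\varepsilon\to0$. By Theorem \ref{thm:JX}, the limit of $\|s_0\|_q$ is at most $C_q\|X\|_q$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thmA}]
By duality it suffices to work on $S_q$. The necessity is Proposition \ref{prop:nec}. Conversely, assume that $[m]_q\leq1$. By \eqref{eq:holder}, we may take $m$ continuous on $(0,\infty)$. In this proof $d$ is the distance of $M$, so that $m\circ d=\sum_{j\geq0}m_j(2^jd)$ off the diagonal.

To fit this decomposition to partitions, we use translates of the dyadic grid by one third, as in \cite{Mei03}. Let $\psi^0$ be a smooth $1$-periodic function which vanishes on $[-\frac1{10},\frac1{10}]$ and equals $1$ on $[\frac15,\frac45]$, and let $\psi^{1/3}=1-\psi^0$. For $\theta\in\{0,\frac13\}^\nu$ put
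\[\psi_{j,\theta}(y)=\prod_{l=1}^\nu\psi^{\theta_l}\big(2^j\iota_l(y)\big),\qquad\varphi_{j,\theta}(x,y)=\psi_{j,\theta}(y)\,m_j\big(2^jd(x,y)\big).\]
For each $j$, the $\psi_{j,\theta}$ add up to $1$. Since $2^j/3\equiv\pm\frac13$ modulo $1$, the function $\psi_{j,\theta}$ vanishes wherever $\iota(y)$ is within $2^{-j}/10$ of a face of a cube of the grid $\theta+2^{-j}\Z^\nu$.

If $\varphi_{j,\theta}(x,y)\neq0$, then $2^{-j-1}\leq d(x,y)\leq2^{-j+1}$, so $|\iota(x)-\iota(y)|\leq2^{-j-4}$. Thus $\iota(x)$ and $\iota(y)$ lie in the same cube of that grid. They lie in different cubes of $\theta+2^{-j-c}\Z^\nu$, for an integer $c\geq1$ depending only on $\iota$.

Choose $\tilde\eta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and $\chi_R$ as in the proof of Proposition \ref{prop:nec}. Expanding $m_j$ in a Fourier series on $[0,2\pi]$, we get on $M_j$
\[\varphi_{j,\theta}=\frac1{2\pi}\sum_{t\in\Z}\hat m_j(t)k_t,\qquad a=\psi_{j,\theta}(y)\,\tilde\eta(2^jd)\,\chi_R(d).\]
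These amplitudes are bounded uniformly in $j$. By \eqref{eq:PP}, Lemma \ref{lem:gain} applies to $\varphi_{j,\theta}$ and to its transpose. If $m$ vanishes near $0$, only finitely many $j$ occur, and Lemmas \ref{lem:gain} and \ref{lem:finite} already give the result, including for $q=1$.

In general, fix $\theta$ and $0\leq j_0<c$. Let $\cQ^i$ be the partition given by the grid $\theta+2^{-j_0-ci}\Z^\nu$. Up to a constant factor, the symbols $\varphi_{j_0+ci,\theta}$ satisfy the hypotheses of Proposition \ref{prop:glue}, with $\zeta=2^{-c\delta}$. Summing over $\theta$ and $j_0$, we obtain
\[\nm{\textstyle\sum_{j\leq J}m_j(2^jd)}_q\leq C\]
uniformly in $J$. These symbols are continuous, so by Lemma \ref{lem:finite} their completely bounded norms are at most $C$. They converge boundedly to $m\circ d$ almost everywhere, so the multipliers converge strongly on $S_2$. Since the $S_q$ norm is lower semicontinuous on $S_2$, the bound passes to the limit.
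\end{proof}

\begin{coro}\label{coro:sphere}
Let $n,p,q$ be as in Theorem \ref{thmA} and let $m$ be a bounded measurable function on $(0,\pi)$. Fix a smooth function $\chi$ on $[0,\pi]$ which is $1$ near $0$ and satisfies $\chi(r)+\chi(\pi-r)=1$. The $SO(n)$-bi-invariant function $m\circ r$ is an $S_p$-multiplier on $SO(n+1)$ if and only if
\[[\chi\,m]_q+[\chi\,m(\pi-\cdot)]_q<\infty.\]
\end{coro}
\begin{proof}
The kernel $\chi\circ d$ is smooth on the sphere, so it is a completely bounded Schur multiplier. We can therefore treat $\chi m$ and $(1-\chi)m$ separately. Theorem \ref{thmA} applies to the first one, and to the second one after composing one variable with the antipodal map. We pass from the sphere to the group as in Lemma \ref{lem:compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $f$ with compact support in $(0,\infty)$, the conditions $[f]_q<\infty$ and $f\in\cF_q$ are equivalent. So the first assertion follows from Lemmas \ref{lem:kfinite} and \ref{lem:compact} and Theorem \ref{thmA}. Multiplying an arbitrary $K$-finite multiplier by a smooth bi-invariant cutoff and using \eqref{eq:holder}, we see that it agrees almost everywhere on $\Greg$ with a function locally in $\mathcal C^s$.

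For the optimality, choose a non-integer $\lambda$ with $s<\lambda<s'$. Let $f(r)=\chi(r)(r_0-r)_+^\lambda$, where $\chi\in C_c^\infty(0,D)$ and $\chi(r_0)\neq0$. We have $|\hat f(t)|\leq C\jb t^{-1-\lambda}$, so $f\in\cF_{p'}$ because $\lambda>s$. Thus $f\circ r$ is an $S_p$-multiplier, and it is not locally in $\mathcal C^{s'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $q=\min(p,p')$, and let $m(|\cdot|)$ be a Fourier multiplier of norm $1$ on $L^p(\R^n)$, hence on $L^q(\R^n)$. Since $q<\frac{2n}{n+1}$, the necessary condition of Garrig\'os and Seeger (\cite[Thm. 1.1]{GS08}) gives $[m]_q\leq C$. The functions $m^J=\sum_{|j|\leq J}m_j(2^j\cdot)$ are then continuous and compactly supported, and $[m^J]_q\leq C$.

Fix a flat torus. After a dilation by a power of $2$, which does not change $[\,\cdot\,]_q$, any finite family of points of $\R^n$ embeds isometrically in this torus, and the support of $m^J$ lies in $(0,R]$. By Theorem \ref{thmA} and Lemma \ref{lem:finite}, the Schur multiplier with symbol $m^J(|x-y|)$ has completely bounded norm at most $C$ on $S_p(L^2(\R^n))$. For a bounded continuous symbol on an amenable group, this norm is equal to the completely bounded norm of the Fourier multiplier (\cite{NR11,CdlS15}). Hence the multipliers $m^J(|\cdot|)$ are uniformly bounded on $L^p(\R^n;S_p)$. They converge strongly to $m(|\cdot|)$ on $L^2(\R^n;S_2)$, and Fatou's lemma concludes the proof.
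\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:dec} compares two exponents. A cluster of length $\rho$ thickens the range by a factor $\rho$, while interactions at distance $\rho$ decay like $\rho^{-\kappa}$. This is why we need $\kappa>1$. For a symmetric space of higher rank, the thickening is governed by the codimension of the singular $K$-orbits, and the same comparison fails in general. We do not know whether Theorem \ref{thmB} has an analogue there for large finite $p$.
\end{remark}

\end{document}
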